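\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\OP}{\mathcal{O}_{\mathbf P}}
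\newcommand{\oP}{o_{\mathbf P}}
\newcommand{\eps}{\varepsilon}

\title{The microscopic limit of the non-Hermitian minor process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the joint local eigenvalue statistics of the principal minors of a complex i.i.d.\ matrix in the bulk. Minors whose sizes differ by a bounded amount converge to a universal multi-level point process, a non-Hermitian counterpart of the bead process. Minors whose sizes differ by a diverging amount become independent. We also compute the correlation between any two levels in closed form. It shows a logarithmic attraction between consecutive levels, and at large distances it reduces to the parabolic log-correlated kernel of Cipolloni, Erd\H{o}s and Kolupaiev.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $N\times N$ matrix with independent, identically distributed (i.i.d.) centered complex entries of variance $1/N$, and let $X^{(k)}$ be its lower right $k\times k$ corner. The spectra of all the $X^{(k)}$ form the \emph{non-Hermitian minor process}. In this paper we describe this process in the bulk on the scale of individual eigenvalues. We begin by recalling the Hermitian picture, which is understood on both large and small scales.

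On large scales, the eigenvalues of the minors of a Wigner matrix fluctuate as a Gaussian free field \cite{Bor}. On the scale of the spacing one sees a different object. The GUE minors form a determinantal process of interlacing points \cite{JN}, whose bulk limit \cite{ANvM} is the \emph{bead process} of Boutillier \cite{Bou}. This is a one-parameter family of stationary sequences of sine processes. Najnudel and Vir\'ag \cite{NV} constructed it for all $\beta$, and Huang \cite{Hua} proved that it is the limit for general Wigner matrices. At the spectral edge, the number of rows that must be removed to decorrelate two minors was found in \cite{BCEHK}.

The study of the non-Hermitian minor process was started by Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK}. They proved that its macroscopic and mesoscopic fluctuations form a $2+1$ dimensional Gaussian field, logarithmically correlated for the parabolic distance, much like the field found for non-Hermitian dynamics in \cite{BCH}. Their test functions see a power of $N$ many eigenvalues. On the microscopic scale $N^{-1/2}$, the available results concern a single level. There the limit is the Ginibre point process \cite{Gin}, and its bulk universality was proved under four moment matching in \cite{TV15} and without matching in \cite{MO}; see \cite{DY,OsR} for real and \cite{OsS} for sparse matrices.

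To our knowledge, no microscopic limit has been identified for two or more levels, even for Gaussian entries. The Hermitian arguments do not carry over. There is no interlacing, and the spectrum of $X^{(k+1)}$ depends on the non-orthogonality of the eigenvectors of $X^{(k)}$. Moreover, the Schur decomposition, which underlies \cite{Gin,MO}, does not respect the nesting of the minors. The following theorem summarizes our results; the full statements are in Section~\ref{sec:results}.

\begin{theorem}\label{theo:intro}
Let $X$ be a complex i.i.d.\ matrix with finite moments (Assumption~\ref{ass}), let $|z_0|<1$, and put $\theta:=1-|z_0|^2$. Then the point processes
\[
\sqrt N\big(\mathrm{Spec}(X^{(N-j)})-z_0\big),\qquad j=0,1,2,\dots,
\]
converge jointly to a stationary sequence of Ginibre processes whose law depends only on $|z_0|$. In the limit, the correlation function of a point $\zeta$ on level $0$ and a point $\omega$ on level $j$ is $\pi^{-2}\big(1+\cC_j(|\zeta-\omega|^2)\big)$, where
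\begin{equation}\label{eq:Cj}
\cC_j(y):=\frac{\dif^2}{\dif y^2}\left[y^2\int_0^1\ee^{-\beta y}(1-\theta\beta)^j\,\dif\beta\int_0^\infty\frac{\ee^{-\alpha y}}{(1+\theta\alpha)^j}\,\dif\alpha\right].
\end{equation}
If instead $j=j_N\to\infty$, however slowly, then the local process of $X$ is asymptotically independent of the entire matrix $X^{(N-j)}$.
\end{theorem}

For $j=0$ formula \eqref{eq:Cj} gives the Ginibre repulsion $\cC_0(y)=-\ee^{-y}$. For $j=1$ it diverges like $\log(1/y)$ at the origin, so eigenvalues of consecutive minors attract each other. This attraction takes the place of interlacing. For large $j$ and $y$ we recover the kernel of \cite{CEK}. The limit itself has a short description. Take a large Gaussian pencil $A+\zeta B$, and pass from one level to the next by replacing one more of its rows with a copy that has correlation $|z_0|$ with the original.

The proof starts from the observation that $\det(X^{(N-j)}-z)$ is the determinant of $X-z$ with its first $j$ rows replaced by coordinate vectors. Hence all levels $j\le m$ can be read off from the kernel of the last $N-m$ rows of $X-z$. We follow this kernel, as a holomorphic function of $z$, while revealing the rows in blocks of geometrically decreasing size. If $X$ has a small Gaussian component, the rows can be rotated so that the unrevealed ones are almost purely Gaussian. Each block is then a well-conditioned rectangular matrix, and revealing it is a perturbative step. These steps conserve two quantities: the speed at which the kernel moves with $z$, and its normalized overlap with the first $m$ coordinate vectors. The first fixes the density of eigenvalues and the second fixes the correlation between levels. After finitely many steps only a small Gaussian pencil remains. This argument needs just the single-resolvent local law, and it does not use any earlier bulk universality theorem.

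Several ingredients have precedents. Tao and Vu \cite{TV10} reduced the smallest singular values to those of a small Gaussian matrix by revealing most of the rows. Zeros of determinants of Gaussian pencils were studied by Krishnapur \cite{Kri}. Vianna \cite{Via} recently expressed their local limit as an infinite determinant built on the hard edge process. Our Proposition~\ref{prop:det} is a rectangular and perturbed version of this representation, and it is proved by a similar expansion in minors. The Gaussian component is removed by the four moment method of \cite{TV15}, with the interpolation of \cite{KY}. We do not treat real matrices or the spectral edge.

\subsection*{Notations and conventions}
We write $[k]:=\{1,\dots,k\}$, and $\bm{e}_i$ denotes the $i$-th coordinate \emph{row} vector. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. We put $\langle A\rangle:=N^{-1}\Tr A$ and $|A|^2:=A^*A$. Singular values are ordered increasingly, $\sigma_1\le\sigma_2\le\cdots$. If $A$ has full row rank, then $A^+:=A^*(AA^*)^{-1}$. The matrices $A_{\le K}$ and $A_{>K}$ consist of the rows of $A$ with the indicated indices. A \emph{standard Gaussian} matrix has independent circular complex Gaussian entries of variance one.

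Point processes are random measures $\xi$ with the vague topology, and $\xi(f):=\int f\,\dif\xi$. Sequences of point processes carry the product topology. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. The symbols $Y=\OP(a)$ and $Y=\oP(a)$ mean that $Y/a$ is tight, respectively tends to zero in probability. An event holds \emph{with very high probability} if it fails with probability $\mathcal O(N^{-D})$ for every $D$. Finally, $Y\prec a$ means that, for every $c>0$, $|Y|\le N^ca$ with very high probability.

\providecommand{\bm}[1]{\boldsymbol{#1}}

\section{Main results}\label{sec:results}

\begin{assumption}\label{ass}
The entries of $X$ are independent copies of $N^{-1/2}\chi$, where the complex random variable $\chi$ satisfies $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$, and $\E|\chi|^p\le C_p$ for all $p$. The law of $\chi$ may depend on $N$, but the constants $C_p$ may not.
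\end{assumption}

Throughout the paper $z_N\to z_0$ is a deterministic sequence with $|z_0|<1$, and
\[
\rho:=|z_0|,\qquad\theta:=1-\rho^2,\qquad
\Xi^N_j:=\sum_{\lambda\in\mathrm{Spec}(X^{(N-j)})}\delta_{\sqrt N(\lambda-z_N)} .
\]

\subsection{The limiting process}
Let $A,B,A',B'$ be independent $L\times L$ standard Gaussian matrices. For $0\le j\le L$, let $A_j$ be the matrix $A$ with its first $j$ rows replaced by those of $\rho A+\sqrt\theta A'$. Define $B_j$ from $B,B'$ in the same way. Let $\xi^L_j$ be the zero counting measure of
\begin{equation}\label{eq:chain}
\zeta\mapsto\det\big(A_j+L^{-1/2}\zeta B_j\big).
\end{equation}
Each $\xi_j^L$ is a rescaled spherical ensemble \cite{Kri}, and we call $(\xi^L_j)_j$ the \emph{spherical chain}.

To write down its limit, fix $m\ge0$. Let $0<s_1<s_2<\cdots$ be the hard edge process of index $m$. This is the limit in distribution of $(\sqrt L\sigma_j(G))_{j\ge1}$ for an $L\times(L+m)$ standard Gaussian matrix $G$ \cite{For}. Let $(\gamma_{jl})_{j,l\ge1}$ be an independent standard Gaussian array. For Gaussian sequences $g_i=(g_{il})_{l\ge1}$ independent of both, put
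\begin{equation}\label{eq:D}
\cD[g_1,\dots,g_m](\zeta):=\lim_{r\to\infty}\det\begin{pmatrix}(g_{il})_{i\le m,\;l\le m+r}\\[2pt]\big(\delta_{m+j,l}+\zeta\gamma_{jl}/s_j\big)_{j\le r,\;l\le m+r}\end{pmatrix}.
\end{equation}

\begin{theorem}[The limit]\label{theo:limit}
For every $\rho\in[0,1)$ the spherical chain converges in distribution as $L\to\infty$. Denote the limit by $(\xi_j)_{j\ge0}$ and its law by $\mathcal B_\rho$. Let $(g_{il},g'_{il})$ be i.i.d.\ pairs of jointly circular standard Gaussians with $\E g_{il}\overline{g'_{il}}=\rho$. Then $(\xi_0,\dots,\xi_m)$ has the same law as the zero sets of the entire functions
\[
\cD[g_1',\dots,g_j',g_{j+1},\dots,g_m],\qquad j=0,\dots,m .
\]
For these functions the limit \eqref{eq:D} exists in probability, locally uniformly in $\zeta$.
\end{theorem}

\subsection{Universality and decorrelation}

\begin{theorem}[Universality]\label{theo:main}
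Under Assumption~\ref{ass}, $(\Xi^N_j)_{j\ge0}$ converges in distribution to $\mathcal B_{|z_0|}$.
\end{theorem}

For $z_N=z_0$, every $\Xi_j^N(f)$ with $f\in C_c(\C)$ has bounded moments of all orders, because the single-level correlation functions converge \cite[Theorem~1.1]{OsS}. In this case Theorem~\ref{theo:main} therefore also gives the vague convergence of all multi-level correlation functions.

The law $\mathcal B_\rho$ is stationary and reversible in $j$, as one sees by permuting the rows in \eqref{eq:chain}. Applying Theorem~\ref{theo:main} to Gaussian $\chi$ and $z_N=z_0+N^{-1/2}\zeta$ shows that it is invariant under translations of $\C$, and that each level is a Ginibre process of intensity $1/\pi$.

\begin{theorem}[Decorrelation]\label{theo:decor}
Let $X$ satisfy Assumption~\ref{ass}, let $\ell_N\le N$ tend to infinity, and let $\mathcal F_N$ be the $\sigma$-field generated by the rows $\ell_N+1,\dots,N$ of $X$. Then for every $m_0$ and every bounded continuous function $\Upsilon$,
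\[
\E\big[\Upsilon(\Xi^N_0,\dots,\Xi^N_{m_0})\,\big|\,\mathcal F_N\big]\longrightarrow\E\,\Upsilon(\xi_0,\dots,\xi_{m_0})\qquad\text{in }L^2 .
\]
\end{theorem}

The minor $X^{(N-\ell_N)}$ is $\mathcal F_N$-measurable. Together, the two theorems determine the local limit for an arbitrary finite collection of macroscopic levels.

\begin{corollary}\label{cor}
Let $k_1<\dots<k_n\le N$ satisfy $k_i/N\to x_i>0$ and $k_{i+1}-k_i\to\infty$, and let $|z_i|^2<x_i$. Then the $n$ sequences $\big(\sqrt N(\mathrm{Spec}(X^{(k_i-j)})-z_i)\big)_{j\ge0}$ converge jointly to independent sequences with laws $\mathcal B_{|z_i|/\sqrt{x_i}}$.
\end{corollary}

\subsection{The correlation between two levels}

\begin{theorem}[Pair correlation]\label{theo:pair}
Let $(\xi_j)$ have law $\mathcal B_\rho$. For $j\ge1$ and real $f,g\in C_c^\infty(\C)$,
\[
\Cov\big(\xi_0(f),\xi_j(g)\big)=\frac1{\pi^2}\iint f(\zeta)g(\omega)\,\cC_j(|\zeta-\omega|^2)\,\dif^2\zeta\,\dif^2\omega ,
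\]
where $\cC_j$ is given by \eqref{eq:Cj}.
\end{theorem}

\begin{remark}[Small and large distances]\label{rem}
Differentiating under the integral sign gives
\begin{equation}\label{eq:Cj2}
\cC_j(y)=\int_0^1\!\dif\beta\int_0^\infty\!\dif\alpha\,(2-4sy+s^2y^2)\,\ee^{-sy}\Big(\frac{1-\theta\beta}{1+\theta\alpha}\Big)^j,\qquad s:=\alpha+\beta .
\end{equation}
Hence, as $y\to0$,
\[
\cC_1(y)=\frac{1+\rho^2}{1-\rho^2}\log\frac1y+\mathcal O(1),\qquad
\cC_j(y)\to\frac{2(1-\rho^{2j+2})}{(j^2-1)(1-\rho^2)^2}\quad(j\ge2).
\]
So the laws $\mathcal B_\rho$ are distinct, and no two levels are independent. In particular, the condition $\ell_N\to\infty$ in Theorem~\ref{theo:decor} is sharp. In the opposite regime, rescaling $\alpha$ and $\beta$ in \eqref{eq:Cj2} gives, for $\tau>0$ and $\zeta\neq0$,
\[
\lim_{n\to\infty}n^2\,\cC_{\lfloor n\tau\rfloor}(n|\zeta|^2)=\frac{\dif^2}{\dif y^2}\frac{y^2}{(y+\theta\tau)^2}\bigg|_{y=|\zeta|^2}=-(\partial_\zeta\partial_{\overline\zeta})^2\log\big(|\zeta|^2+\theta\tau\big).
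\]
After an integration by parts, this is the mesoscopic covariance of \cite[Theorem~2.5]{CEK}.
\end{remark}

\section{Proof strategy}\label{sec:strategy}

Theorems~\ref{theo:main} and~\ref{theo:decor} both come from a statement about two copies of the process. Fix $0\le m_0\le m$. Let $\widehat X$ be obtained from $X$ by resampling the rows $m_0+1,\dots,m$, and let $\widehat\Xi^N_j$ be its local processes. For the spherical chain, multiply the rows $m_0+1,\dots,m$ of $A$ and $B$ by $\rho^2$, and add to them $\sqrt{1-\rho^4}$ times independent standard Gaussian rows. Call the resulting chain $\widehat\xi^L_j$.

\begin{proposition}\label{prop:double}
The families $(\Xi_j^N,\widehat\Xi^N_j)_{j\le m_0}$ and $(\xi^L_j,\widehat\xi^L_j)_{j\le m_0}$ converge in distribution to the same limit.
\end{proposition}

After collecting some known results, we state the three inputs of the proof: a limit theorem for Gaussian determinants, the elimination of rows, and the removal of the Gaussian component.

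\subsection{Known results}
Let $G^z(\ii\eta)$ be the resolvent at $\ii\eta$ of the Hermitization $\left(\begin{smallmatrix}0&X-z\\(X-z)^*&0\end{smallmatrix}\right)$. Let $v=v(z,\eta)$ be the unique positive solution of
\begin{equation}\label{eq:v}
\frac1v=\eta^2(1+v)+\frac{|z|^2}{1+v}.
\end{equation}

\begin{theorem}\label{theo:known}
Let $X$ satisfy Assumption~\ref{ass}. Then $\|X\|\le3$ with very high probability. Uniformly for $z$ in a compact subset of the open unit disk and $N^{-2}\le\eta\le1$, we have $\eta v\sim1$ and
\begin{gather}
\big\langle(|X-z|^2+\eta^2)^{-1}\big\rangle-v\prec\frac1{N\eta^2},\qquad
\big\langle(|X-z|^2+\eta^2)^{-1}(X-z)^*\big\rangle+\frac{\overline zv}{1+v}\prec\frac1{N\eta},\label{eq:ll}\\
\max_{a,b}|G^z(\ii\eta)_{ab}|\prec1+\frac1{N\eta}.\label{eq:entry}
\end{gather}
Moreover, there is a constant $C_0$ such that
\begin{equation}\label{eq:lsv}
\PP\big(\sigma_1(X-z)\le u/N\big)\lesssim u\quad(u\ge N^{-1/2}),\qquad \PP\big(\sigma_1(X-z)\le N^{-C_0}\big)\lesssim N^{-10}.
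\end{equation}
\end{theorem}

The bounds \eqref{eq:ll}--\eqref{eq:entry} are the local law \cite{AEK}, \cite[Theorem~3.1]{CES}; see \cite[Theorem~3.2]{CEK} for the version used here. By a net argument they hold simultaneously in $z$. The two bounds in \eqref{eq:lsv} are from \cite{PZ} and \cite[Theorem~2.5]{TV08}, respectively.

We also use three standard facts. First, let $G$ be an $a\times b$ standard Gaussian matrix with $d:=b-a\ge1$. The diagonal entries of $(GG^*)^{-1}$ are reciprocals of Gamma$(d+1)$ variables, and $\PP(\sigma_1(G)\le u)\le(bu^2)^{d+1}/((d+1)!)^2$ by the density bound in \cite{CD}. Thus $\E\|G^+\|_2^2=a/d$, and as $d\to\infty$,
\begin{equation}\label{eq:wishart}
\|G^+\|_2^2=(1+\oP(1))\,a/d,\qquad\|G^+\|=\OP(\sqrt b/d).
\end{equation}
Second, for deterministic $S_1,S_2$, the Chevet--Gordon inequality \cite{Gor} gives
\begin{equation}\label{eq:chevet}
\E\|S_1GS_2\|\lesssim\|S_1\|\|S_2\|_2+\|S_1\|_2\|S_2\| .
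\end{equation}
Third, let $Q$ be a $k\times k'$ isometry whose range is uniformly distributed. For a unit row vector $y$, the variable $\|yQ\|^2$ has the Beta$(k',k-k')$ distribution. Hence, for deterministic $S$,
\begin{equation}\label{eq:haar}
\E\|SQ\|_2^2=\frac{k'}k\|S\|_2^2,\qquad\|SQ\|_2^2=\frac{k'}k\|S\|_2^2\big(1+\OP(k'^{-1/2})\big).
\end{equation}

\subsection{Gaussian determinants}
The next proposition shows that the limit \eqref{eq:D} is insensitive to the details of the pencil.

\begin{proposition}\label{prop:det}
Fix $m$, $q$ and a $q\times q$ matrix $\Gamma\ge0$. Let $G$ be an $L\times(L+m)$ standard Gaussian matrix. Independently of $G$, let $p_1(\zeta),\dots,p_q(\zeta)$ be random row vectors in $\C^{L+m}$, and let $B(\zeta)$, $\dot B$ be random $L\times(L+m)$ matrices. Assume that $p_a$ and $B$ are holomorphic on disks exhausting $\C$, and that the following hold as $L\to\infty$, locally uniformly in $\zeta$.
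\begin{enumerate}
\item[(i)] $L^{-1}p_a(0)p_b(0)^*=\Gamma_{ab}+\oP(1)$ and $\|p_a(\zeta)-p_a(0)\|=\oP(\sqrt L)$.
\item[(ii)] $\|B(\zeta)-\zeta\dot B\|_2=\oP(\sqrt L)$.
\item[(iii)] There is a random matrix $\Omega\ge0$, with $\Tr\Omega=1+\oP(1)$ and $\|\Omega\|=\oP(1)$, such that given $\Omega$ and $(p_a(0))_a$ the rows of $\dot B$ are independent circular Gaussian vectors with covariance $\Omega$.
\end{enumerate}
Then there is a random number $c_L\ne0$ such that
\begin{equation}\label{eq:detconv}
c_L^{-1}\det\begin{pmatrix}(p_{a_i}(\zeta))_{i\le m}\\G+B(\zeta)\end{pmatrix}\longrightarrow\cD[g_{a_1},\dots,g_{a_m}](\zeta)
\end{equation}
in distribution, locally uniformly in $\zeta$ and jointly in $a_1,\dots,a_m\in[q]$. Here $(g_{al})$ is circular Gaussian with $\E g_{al}\overline{g_{bl'}}=\Gamma_{ab}\delta_{ll'}$, and the limit \eqref{eq:D} exists in probability, locally uniformly.
\end{proposition}

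For the decorrelation we need to know that the spherical chain is sensitive to resampling. Let $\Upsilon_L:=\Upsilon(\xi^L_0,\dots,\xi^L_{m_0})$, with $\Upsilon$ real, bounded and continuous. Let $\E_i$ denote integration over the $i$-th rows of $A$ and $B$.

\begin{lemma}\label{lem:resample}
Put $V_L(s):=\Var\big[\E_{m_0+1}\cdots\E_{m_0+s}\Upsilon_L\big]$. Then $\lim_{s\to\infty}\limsup_{L\to\infty}V_L(s)=0$.
\end{lemma}

Proposition~\ref{prop:det} and Lemma~\ref{lem:resample} are proved in Section~\ref{sec:det}.

\subsection{Elimination of rows}\label{sec:elim}
Fix $\eps>0$ such that $1/\eps$ is a sufficiently large integer. We use the parameters
\[
t:=N^{-\eps^2},\quad M:=\lceil N^{\eps/10}\rceil,\quad\delta:=N^{-\eps/4},\quad\Lambda:=N^{5\eps},\quad R:=N^{1/100},\quad L:=\lceil N^{1/10}\rceil .
\]
The \emph{scales} are the integers $L,LM,LM^2,\dots,K_0$, where $K_0:=LM^{9/\eps-10}\sim N^{1-\eps}$. Their number does not depend on $N$. With $\alpha_K:=R\Lambda K^{-1/2}$, we have for large $N$
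\begin{equation}\label{eq:param}
t^{-1}\sqrt{K_0/N}\le\delta,\qquad Mt^{-1/2}\le\Lambda,\qquad\delta M^{3/2}+M^2\alpha_L+\Lambda/R\to0 .
\end{equation}

Suppose that $X=X_0+\sqrt{t/N}\,X_G$, where $X_0$ satisfies Assumption~\ref{ass} and $X_G$ is an independent standard Gaussian matrix. Let $J$ be the $(N-m)\times N$ matrix that selects the last $N-m$ rows. Choose a unitary $W$, as a function of $JX_0$, such that the rows of $W^*J(X_0-z_N)$ are orthogonal and have increasing norms. With $z_\zeta:=z_N+N^{-1/2}\zeta$, put
\[
\cY(\zeta):=\sqrt{N/t}\;W^*J(X-z_\zeta)=\cG+D-\zeta T,
\]
where
\[
\cG:=W^*JX_G,\qquad D:=\sqrt{N/t}\;W^*J(X_0-z_N),\qquad T:=t^{-1/2}W^*J .
\]
The matrix $\cG$ is standard Gaussian, and it is independent of $X_0$ and of the first $m$ rows of $X$.

For a matrix-valued power series $F(\zeta)=\sum_jF_j\zeta^j$ we use the submultiplicative norm $\|F\|_R:=\sum_jR^j\|F_j\|$. A \emph{frame at scale $K$} is an $N\times(K+m)$ power series $\Psi$ with $\|\Psi\|_R<\infty$ such that, for all $|\zeta|\le R$,
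\[
\text{the columns of $\Psi(\zeta)$ are a basis of }\ker\cY_{>K}(\zeta),\qquad\text{and}\qquad\Psi_0^*\Psi(\zeta)=I .
\]
Thus $\Psi_0$ is an isometry, and $\Theta:=\Psi-\Psi_0$ satisfies $\Psi_0^*\Theta=0$.

\begin{proposition}\label{prop:frame}
For every scale $K$ there is a function $\Psi$ of $JX_0$ and $\cG_{>K}$ which, with probability $1-o(1)$, is a frame at scale $K$. It satisfies, for $i,i'\le m$,
\begin{gather}
\|\Theta\|_R=\OP(\alpha_K),\qquad\|\Psi_1\|_2^2=1+\oP(1),\label{eq:F1}\\
\|\bm e_i\Psi\|_R=\OP\big(\sqrt{K/N}\big),\qquad(\Psi_0\Psi_0^*)_{ii'}=\frac K{N\theta}\big(\delta_{ii'}+\oP(1)\big),\label{eq:F2}\\
\|D_{\le K}\|=\OP\big(K/\sqrt{Nt}\big),\qquad\|T_{\le K}\Psi_0\|_2=\OP\big(\delta\sqrt K\big).\label{eq:F3}
\end{gather}
\end{proposition}

This is the main technical result, and it is proved in Section~\ref{sec:frame}. The second relations in \eqref{eq:F1} and \eqref{eq:F2} are the two conservation laws mentioned in the introduction. The bounds \eqref{eq:F3} say that the unrevealed rows are almost Gaussian. On the exceptional event we let $\Psi$ be a constant isometry.

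\subsection{Removing the Gaussian component}
Given $\chi$, let $b$ be an independent Bernoulli variable with mean $(1+t)^{-3}$, and let $g$ be an independent standard Gaussian. Put
\begin{equation}\label{eq:chit}
\chi_0:=(1+t)^{3/2}\,b\chi,\qquad\widetilde\chi:=(1+t)^{-1/2}\big(\chi_0+\sqrt t\,g\big).
\end{equation}
Both variables satisfy Assumption~\ref{ass}. The mixed moments of $\widetilde\chi$ and $\chi$ agree up to degree three, and they differ by $\mathcal O(t)$ in degree four.

\begin{lemma}\label{lem:gft}
If $(\Xi^N_j,\widehat\Xi^N_j)_{j\le m_0}$ converges in distribution for the entry law $\widetilde\chi$, then it converges to the same limit for $\chi$.
\end{lemma}

The proof is given in Appendix~\ref{sec:gft}.

\section{Universality and decorrelation: Proof of Theorems~\ref{theo:limit}--\ref{theo:decor}}

\begin{proof}[Proof of Proposition~\ref{prop:double} and of Theorems~\ref{theo:limit} and~\ref{theo:main}]
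We apply Proposition~\ref{prop:det} twice, each time with $2m$ rows $p_1,p_1',\dots,p_m,p_m'$ and with
\begin{equation}\label{eq:Gamma}
\Gamma=\bigoplus_{i=1}^m\begin{pmatrix}1&\rho_i\\\rho_i&1\end{pmatrix},\qquad\rho_i:=\begin{cases}\rho,&i\le m_0,\\\rho^2,&i>m_0.\end{cases}
\end{equation}
In every determinant that we use, the $i$-th row is either $p_i$ or $p_i'$. The value of its limit at $\zeta=0$ is then the determinant of an $m\times m$ standard Gaussian matrix, which is almost surely non-zero. By Hurwitz's theorem, \eqref{eq:detconv} implies the joint convergence of the zero sets.

\emph{The spherical chain.} Take the chain of size $L+m$. Let $p_i$ be the $i$-th row of $A+(L+m)^{-1/2}\zeta B$. Let $p_i'$ be the row that replaces it, on level $i$ if $i\le m_0$, and in the chain $\widehat\xi$ if $i>m_0$. Put $G:=A_{>m}$ and $\dot B:=(L+m)^{-1/2}B_{>m}$, and take $B(\zeta):=\zeta\dot B$. The hypotheses hold with $\Omega=(L+m)^{-1}I$, by the law of large numbers. For $m_0=m$ this proves Theorem~\ref{theo:limit}.

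\emph{The minor process.} By Lemma~\ref{lem:gft} we may assume that the entry law is $\widetilde\chi$. Multiplying the matrix by $\sqrt{1+t}$ changes $z_N$ and $\zeta$ only by a factor $1+o(1)$. We may therefore work in the setting of Section~\ref{sec:elim}. Let $\Psi$ be the frame at scale $L$, and let $\Psi_\perp$ be an isometry onto the orthogonal complement of the range of $\Psi_0$. Since $\Psi_0^*\Psi=I$, the determinant of $(\Psi(\zeta),\Psi_\perp)$ is a non-zero constant. Multiplying by this matrix from the right, we get for any $m\times N$ matrix $S$
\begin{equation}\label{eq:reduce}
\det\begin{pmatrix}S\\J(X-z_\zeta)\end{pmatrix}=\mathrm{const}\cdot\det\big(\cY_{>L}(\zeta)\Psi_\perp\big)\,\det\begin{pmatrix}S\Psi(\zeta)\\\cY_{\le L}(\zeta)\Psi(\zeta)\end{pmatrix}.
\end{equation}
The first determinant on the right has no zeros in $|\zeta|\le R$, because $\Psi(\zeta)$ spans the kernel of $\cY_{>L}(\zeta)$. Let $X_i$ be the $i$-th row of $X$. If the rows of $S$ are $\bm e_i$ for $i\le j$ and $X_i-z_\zeta\bm e_i$ for $j<i\le m$, then the left-hand side is $\det(X^{(N-j)}-z_\zeta)$. The same applies to $\widehat X$. Choose a phase $\omega_0$ with $-z_0\overline{\omega_0}=\rho$, and set
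\[
p_i:=\sqrt{N\theta}\,(X_i-z_\zeta\bm e_i)\Psi(\zeta),\qquad
p_i':=\sqrt{N\theta}\begin{cases}\omega_0\,\bm e_i\Psi(\zeta),&i\le m_0,\\(\widehat X_i-z_\zeta\bm e_i)\Psi(\zeta),&i>m_0.\end{cases}
\]
Write $\cY_{\le L}\Psi=G+B(\zeta)$, where
\[
G:=\cG_{\le L}\Psi_0,\qquad B(\zeta):=\cG_{\le L}\Theta(\zeta)+(D_{\le L}-\zeta T_{\le L})\Psi(\zeta),\qquad\dot B:=\cG_{\le L}\Psi_1 .
\]
Because $\Psi_0^*\Theta=0$, the matrix $G$ is standard Gaussian and independent of $B,\dot B,p_i,p_i'$. We now check (i)--(iii), for $\zeta$ in a compact set.

By \eqref{eq:F1}, $\|\Psi_1\|=\OP(\alpha_L/R)=\oP(1)$. This gives (iii) with $\Omega=\Psi_1^*\Psi_1$. Again by \eqref{eq:F1},
\[
\sum_{j\ge2}|\zeta|^j\|\Psi_j\|_2=\OP\big(\sqrt L\,R^{-2}\alpha_L\big)=\OP(\Lambda/R)=\oP(1).
\]
Hence $\|\cG_{\le L}(\Theta(\zeta)-\zeta\Psi_1)\|_2=\oP(\sqrt L)$ and $\|\Theta(\zeta)\|_2=\OP(1)$. By \eqref{eq:F3}, the remaining part of $B(\zeta)$ has Hilbert--Schmidt norm $\OP(L^{3/2}/\sqrt{Nt}+\delta\sqrt L+t^{-1/2})=\oP(\sqrt L)$. This proves (ii).

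For (i), note that the rows $X_i$ ($i\le m$) and $\widehat X_i$ ($m_0<i\le m$) are independent of each other and of $\Psi$. A second moment computation shows that, after multiplication by $\sqrt{N/L}\,\Psi_0$, these rows are asymptotically orthonormal and asymptotically orthogonal to the vectors $\sqrt{N/L}\,\bm e_i\Psi_0$. By \eqref{eq:F2}, the latter vectors are asymptotically orthogonal to each other, with squared norm $1/\theta$. Therefore $L^{-1}\|p_i(0)\|^2\to\theta+\rho^2=1$, and likewise for $p_i'$. Moreover $L^{-1}p_i(0)p_i'(0)^*$ tends to $-z_0\overline{\omega_0}=\rho$ for $i\le m_0$, and to $|z_0|^2$ for $i>m_0$. This is \eqref{eq:Gamma}. Finally,
\[
\|X_i\Theta(\zeta)\|+\|\widehat X_i\Theta(\zeta)\|=\OP(N^{-1/2}),\qquad\|\bm e_i\Theta(\zeta)\|=\OP\big(R^{-1}\sqrt{L/N}\big),
\]
which gives the second part of (i).

The two families thus have the same limit, and Proposition~\ref{prop:double} follows. Theorem~\ref{theo:main} is the case $m_0=m$.
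\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:decor} and Corollary~\ref{cor}]
We may assume that $\Upsilon$ is real. By Theorem~\ref{theo:main} it is enough to show that the variance of the conditional expectation tends to zero. Fix $m>m_0$. For large $N$, this variance can only increase if we condition on all the rows outside $\{m_0+1,\dots,m\}$ instead of on $\mathcal F_N$. It then becomes $\Cov(\Upsilon(\Xi^N),\Upsilon(\widehat\Xi^N))$. By Proposition~\ref{prop:double}, this covariance converges to
\[
\lim_{L\to\infty}\Cov\big(\Upsilon_L,\;\mathcal T_{m_0+1}\cdots\mathcal T_m\Upsilon_L\big),
\]
where $\mathcal T_i$ is the Ornstein--Uhlenbeck operator with correlation $\rho^2$ acting on the $i$-th rows of $A$ and $B$. It has eigenvalue $\rho^{2d}$ on the $d$-th Wiener chaos, so $0\le\mathcal T_i\le\rho^2+\theta\,\E_i$. Operators with different $i$ act on different variables, so these inequalities may be multiplied. Since $\Upsilon_L$ is symmetric in the rows with index larger than $m_0$, the covariance is at most $\E V_L(S_m)$, where $S_m$ is binomial with parameters $m-m_0$ and $\theta$. Now let $L\to\infty$ and then $m\to\infty$, and use Lemma~\ref{lem:resample}.

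For the corollary, apply the theorem to $\sqrt{N/k_n}\,X^{(k_n)}$ at the point $\sqrt{N/k_n}\,z_n$, with $\ell=k_n-k_{n-1}$, and use induction on $n$.
\end{proof}

\section{Proof of Proposition~\ref{prop:det} and Lemma~\ref{lem:resample}}\label{sec:det}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
Put $n:=L+m$ and write $G=U(0,\Sigma)V^*$. Here $\Sigma=\mathrm{diag}(\sigma_1,\dots,\sigma_L)$, and $U,V$ are Haar unitary matrices of sizes $L,n$, with columns $u_j,v_l$. We choose the decomposition uniformly at random among all possible ones, so that $U,V,\Sigma$ are independent. Let $p$ be the matrix with rows $p_{a_i}$, and let $c_L:=\det(U\Sigma)\det V^*$. The left-hand side of \eqref{eq:detconv} is
\[
f:=\det\begin{pmatrix}pV\\(0,I)+\Sigma^{-1}U^*BV\end{pmatrix}=\sum_{\mathcal J\subset[L]}f_{\mathcal J},\qquad
f_{\mathcal J}:=\Big(\prod_{j\in \mathcal J}\sigma_j^{-1}\Big)\det\left[\begin{pmatrix}p\\(u_j^*B)_{j\in \mathcal J}\end{pmatrix}(v_l)_{l\in[m]\cup(m+\mathcal J)}\right].
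\]
The truncated sum $f^{[r]}:=\sum_{\mathcal J\subset[r]}f_{\mathcal J}$ is the upper left $(m+r)\times(m+r)$ minor of the same matrix.

\emph{Step 1: the truncated sum.} For fixed $r$, $f^{[r]}$ is a fixed polynomial in the variables
\begin{equation}\label{eq:data}
(\sqrt L\sigma_j)^{-1},\qquad p_a(\zeta)v_l,\qquad\sqrt L\,u_j^*B(\zeta)v_l\qquad(j\le r,\ l\le m+r).
\end{equation}
For deterministic $S$ we have $\E|u_j^*Sv_l|^2=\|S\|_2^2/(Ln)$, and for a deterministic row $y$ we have $\E|yv_l|^2=\|y\|^2/n$. By (i), (ii) and Cauchy's formula, we may therefore replace $p_a(\zeta)$ by $p_a(0)$ and $B(\zeta)$ by $\zeta\dot B$ in \eqref{eq:data}, with a locally uniform error $\oP(1)$. By (i), the variables $p_a(0)v_l$ converge to $g_{al}$, independently of $\Sigma$. Given $G,U,V,\Omega$ and $(p_a(0))_a$, the array $(\sqrt L\,u_j^*\dot Bv_l)$ has independent Gaussian rows with covariance $(Lv_l^*\Omega v_{l'})_{l,l'}$. Given $\Omega$, the entries of this covariance have mean $\delta_{ll'}(L/n)\Tr\Omega$ and variance $\mathcal O(\Tr\Omega^2)=\oP(1)$. So the array converges to an independent standard Gaussian array. Hence $f^{[r]}$ converges to the $r$-th determinant in \eqref{eq:D}.

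\emph{Step 2: the remainder.} Fix a disk. By (i)--(iii), outside an event of small probability we have $\|p_a(\zeta)\|^2+\|B(\zeta)\|_2^2\le CL$ on the disk. We average over $U$ and $V$. The terms $f_{\mathcal J}$ are orthogonal, because the phases of the columns of $U$ are independent and uniform. For a $d\times n$ matrix $S$, the Cauchy--Binet formula and the exchangeability of the columns of $V$ show that any $d\times d$ minor of $SV$ has mean square $\det(SS^*)/\binom nd$. Similarly, any principal $k\times k$ minor of $U^*BB^*U$ has mean at most $\|B\|_2^{2k}/\big(k!\binom Lk\big)$. Put $k:=|\mathcal J|$ and $x_j:=(L\sigma_j^2)^{-1}$. Hadamard's inequality and $\binom nd\ge n^d/(\ee^dd!)$ give
\[
\E_{U,V}|f_{\mathcal J}|^2\le\frac{(CL)^{m+k}}{k!\binom Lk\binom n{m+k}}\prod_{j\in \mathcal J}\sigma_j^{-2}\le C_1^{k+1}\,k!\prod_{j\in \mathcal J}x_j .
\]
Writing $k!=\int_0^\infty\tau^k\ee^{-\tau}\dif\tau$, we obtain
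\begin{equation}\label{eq:tail}
\E_{U,V}|f-f^{[r]}|^2\le C_1^2\Big(\sum_{j>r}x_j\Big)\int_0^\infty\tau\ee^{-\tau}\prod_j(1+C_1\tau x_j)\,\dif\tau .
\end{equation}
By interlacing, $\sum_{j>r}\sigma_j^{-2}\le\|(G_{>r})^+\|_2^2$. Therefore
\begin{equation}\label{eq:xtail}
\E\sum_{j>r}x_j\le\frac1r .
\end{equation}
In particular, for large $r_0$ we have $C_1\sum_{j>r_0}x_j\le1/2$ with probability close to one. The product in \eqref{eq:tail} is then at most $(1+C_1\tau x_1)^{r_0}\ee^{\tau/2}$, so the integral is $\OP(1)$. By \eqref{eq:tail}, \eqref{eq:xtail} and Cauchy's formula, $f-f^{[r]}$ tends to zero in probability on smaller disks as $r\to\infty$, uniformly in large $L$. By Step~1, the determinants in \eqref{eq:D} therefore form a Cauchy sequence in probability, and \eqref{eq:detconv} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resample}]
It suffices to show that $V_L(s)\to0$ along any sequence with $s\to\infty$ and $s/L\to0$. Take two copies of the chain of size $L+m_0$ that differ by resampling $s$ rows of $A$ and $B$. Their covariance is $V_{L+m_0}(s)$. We use the notation of the previous proof with $m=m_0$, and mark the second copy by a tilde. By Step~2, it is enough to show for fixed $r$ that the variables \eqref{eq:data} of the two copies are asymptotically independent.

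Given $G,\widetilde G$ and their singular vectors, the variables $p_a(0)v_l$ and $\sqrt L\,u_j^*\dot Bv_l$ of both copies are jointly Gaussian. Their covariances within one copy are deterministic. Their covariances between the copies are bounded by $\max_{l,l'\le m+r}|v_l^*\widetilde v_{l'}|$. We must therefore show that this maximum tends to zero, and that the small singular values of $G$ and $\widetilde G$ become independent.

Write $G=\binom gF$ and $\widetilde G=\binom{\widetilde g}F$, where $F$ consists of the $L-s$ common rows. Let $Q$ be an isometry onto $\ker F$, which has dimension $s+m$. For $l\le m+r$ we have $\|Fv_l\|\le\sigma_r=\OP(L^{-1/2})$. By \eqref{eq:wishart}, $v_l$ is then within $\OP(1/s)$ of $\ker F$, and the same holds for $\widetilde v_l$. Given $F$, the two copies are independent, and their laws are invariant under rotations of $\ker F$. Hence $v_l^*\widetilde v_{l'}=\OP(s^{-1/2})$.

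For the singular values we follow the idea of \cite{TV10}. The matrix $g_0:=gQ$ is standard Gaussian of size $s\times(s+m)$, and it is independent of $(F,gF^+)$. One checks directly that
\[
G^+=\big(Qg_0^+,\;F^+-Qg_0^+gF^+\big).
\]
Both $\|g_0^+\|=\OP(\sqrt s)$ and $\|F^+\|=\OP(\sqrt L/s)$ are $\oP(\sqrt L)$. So, up to $\oP(1)$, the numbers $(\sqrt L\sigma_j)^{-1}$ are the largest singular values of $(\sqrt s\,g_0)^+Z$, where $Z:=\sqrt{s/L}\,gF^+$. Given $F$, the rows of $Z$ are independent Gaussian vectors. By \eqref{eq:wishart}, their covariance has trace $1+\oP(1)$ and norm $\OP(1/s)$. Express $Z$ in the basis of left singular vectors of $g_0$. For fixed $r'$, the first $r'$ rows of $Z$ are asymptotically orthonormal. By \eqref{eq:xtail} for $g_0$, the other rows contribute a matrix of squared Hilbert--Schmidt norm $\OP(1/r')$ to $(\sqrt s\,g_0)^+Z$. Letting $r'\to\infty$, we find
\[
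(\sqrt L\sigma_j(G))^{-1}-(\sqrt s\,\sigma_j(g_0))^{-1}=\oP(1).
\]
The same holds for the second copy. Since $g_0$ and $\widetilde g_0$ are independent, the proof is complete.
\end{proof}

\section{Proof of Proposition~\ref{prop:frame}}\label{sec:frame}

We first construct the frame at the largest scale $K_0$, where we can afford to lose powers of $N^\eps$. We then pass from each scale to the next. In this section, constants in exponents do not depend on $\eps$.

\subsection{The largest scale}\label{sec:first}
Put $k:=K_0+m$ and $J_0:=(W^*J)_{>K_0}$. The matrix $J_0$ has size $(N-k)\times N$ and orthonormal rows. Fix a small closed disk around $z_0$ inside the unit disk. Keeping $W$ fixed, define for $z$ in this disk
\[
A:=J_0(X_0-z),\qquad Y:=J_0(X-z),\qquad H:=(YY^*)^{-1},\qquad P:=I-Y^+Y .
\]
Thus $Y-A$ is a Gaussian matrix with entries of variance $\tau:=t/N$, and $P$ is the projection onto $\ker Y$. We condition on $X_0$ and assume that it satisfies $\|X_0\|\le3$ and \eqref{eq:ll}. In this subsection $\E$ is the conditional expectation.

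\begin{lemma}\label{lem:smin}
For every fixed $p$, we have $\E\|Y^+\|^p\lesssim\Lambda^p$, uniformly in $z$.
\end{lemma}

\begin{proof}
Split the rows of $Y$ into at most $3N/k$ blocks of at most $k/2$ rows each. For a block $b$, let $Q_b$ be an isometry onto a $k$-dimensional subspace of the kernel of all the other rows. Put $Z_b:=(\tau k)^{-1/2}Y_bQ_b$. A unit row vector $x$ has a block with $\|x_b\|^2\ge k/(3N)$, and $\|xY\|\ge\|x_bY_bQ_b\|$. Hence
\[
\|Y^+\|\lesssim N^{\eps}t^{-1/2}\max_b\sigma_1(Z_b)^{-1}.
\]
Given the other rows, $Z_b$ is $k^{-1/2}$ times a standard Gaussian matrix, plus a fixed matrix of norm at most $N^\eps$. Let $u\le N^{-3\eps}$. Then $\PP(\|Z_b\|>u^{-1/2})\le\ee^{-ck/u}$. For a fixed unit vector $x$, bounding the Gaussian density by its maximum gives $\PP(\|xZ_b\|\le2u)\le(Cu^2)^k$. The unit sphere has a $u^{3/2}$-net with at most $(3u^{-3/2})^k$ points. Therefore
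\[
\PP(\sigma_1(Z_b)\le u)\le(Cu^{1/2})^k+\ee^{-ck/u}.
\]
Summing over $b$ and integrating over $u$ proves the lemma.
\end{proof}

Let $\cE$ denote any scalar or matrix of norm $\mathcal O(N^{-1/2+C\eps})$. We have the differentiation rules
\begin{equation}\label{eq:diff}
\dif Y^+=-Y^+(\dif Y)Y^++P(\dif Y)^*H,\qquad\dif H=-H(\dif Y)Y^+-(Y^+)^*(\dif Y)^*H .
\end{equation}
Together with Lemma~\ref{lem:smin} and the Gaussian Poincar\'e inequality, they show that each of
\begin{equation}\label{eq:conc}
\phi:=\tau\Tr H,\qquad\kappa:=\langle PJ_0^*HJ_0\rangle,\qquad P_{ii'}
\end{equation}
has standard deviation $\cE$. It remains to compute expectations. For $w>0$ put
\[
h(z,w):=t\big\langle(A^*A+w)^{-1}\big\rangle,\qquad\psi(z,w):=\big\langle(A^*A+w)^{-1}A^*J_0\big\rangle .
\]
Since $A$ has a kernel of dimension at least $k$, the equation $h(z,w)=1$ has a unique root $w_*(z)$, and $w_*\ge\tau k$. By the Cauchy--Schwarz inequality, $\partial_w(1/h)\ge1/t$. Hence
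\begin{equation}\label{eq:stab}
|w-w_*(z)|\le t\,|1/h(z,w)-1| .
\end{equation}

\begin{lemma}\label{lem:mean}
Uniformly in $z$, we have $\E Y^+=(A^*A+w_*)^{-1}A^*+\cE$ and $\E P=\tau k(A^*A+w_*)^{-1}+\cE$.
\end{lemma}

\begin{proof}
Apply Gaussian integration by parts, using \eqref{eq:diff}, to the products $(Y-A)Y^+$, $(Y-A)^*H$ and $Y^+(Y-A)$. This gives, respectively,
\[
I-A\,\E Y^+=\tau k\,\E H,\qquad A^*\E H=\E(1+\phi)Y^+,\qquad I-(\E Y^+)A=\E(1+\phi)P .
\]
In the last two identities we may replace $\phi$ by $\E\phi$, at the cost of an error $\cE$. Put $w:=\tau k(1+\E\phi)$, so that $w\ge\tau k\ge N^{-2\eps}$. The first two identities give $(A^*A+w)\E Y^+=A^*+\cE$. The third then gives $\E P=\tau k(A^*A+w)^{-1}+\cE$. Taking the trace and using $\Tr P=k$, we find $h(z,w)=1+\cE$. By \eqref{eq:stab}, $w=w_*+\cE$.
\end{proof}

We now evaluate these expressions with the local law. Equation \eqref{eq:v} has the solution $v=1/t$ when $\eta^2$ equals
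\[
w_0(z):=\frac{t^2}{1+t}\Big(1-\frac{|z|^2}{1+t}\Big)\sim t^2 .
\]
The matrices $A^*A$ and $|X_0-z|^2$ differ by rank at most $k$, and so do $J_0^*J_0$ and $I$. By \eqref{eq:ll} we get $h(z,w_0)=1+\mathcal O(k/(Nt))$ and $\psi(z,w_0)=-\overline z/(1+t)+\mathcal O(k/(Nt^2))$. With \eqref{eq:stab} this yields, uniformly in the disk,
\begin{equation}\label{eq:wstar}
w_*(z)=w_0(z)+\mathcal O(k/N),\qquad\psi_*(z):=\psi(z,w_*(z))=-\frac{\overline z}{1+t}+\mathcal O(t^{-C}k/N).
\end{equation}

\begin{lemma}\label{lem:const}
At $z=z_N$ we have $\E\kappa=1+o(1)$ and $\|\E P\|\lesssim k/(Nt)$. Moreover, in probability with respect to $X_0$,
\[
\E P_{ii'}=\frac k{N\theta}\big(\delta_{ii'}+o(1)\big)\qquad(i,i'\le m),
\]
and the first bound in \eqref{eq:F3} holds at every scale.
\end{lemma}

\begin{proof}
If $|F|\le a$ and $|\nabla^2F|\le b$ on the disk, with $a\le b$, then $|\nabla F(z_N)|\lesssim\sqrt{ab}$. We use this twice. Since $|\partial_wh|\ge1/t$ at the root, implicit differentiation shows that $|\nabla^2\psi_*|\le t^{-C}$. Then \eqref{eq:wstar} gives
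\[
\partial_{\overline z}\psi_*(z_N)=-(1+t)^{-1}+\mathcal O\big(t^{-C}\sqrt{k/N}\big)=-1+o(1).
\]
Next, by Lemma~\ref{lem:mean} the function $\E\langle Y^+J_0\rangle-\psi_*$ is $\cE$. By Lemma~\ref{lem:smin} its second derivatives are at most $N^{C\eps}$. So its gradient at $z_N$ is $o(1)$. Finally, $\partial_{\overline z}\langle Y^+J_0\rangle=-\kappa$ by \eqref{eq:diff}. This proves the first claim. The bound on $\|\E P\|$ follows from Lemma~\ref{lem:mean} and $w_*\sim t^2$.

Let $\sigma_i$ be the singular values of $X_0-z_N$, and put $n(\eta):=\sum_i\eta^2/(\sigma_i^2+\eta^2)$. By \eqref{eq:ll}, $n(\eta)\sim N\eta$ for $N^{-0.95}\le\eta\le1$. For any $C\ge1$,
\[
n(\eta)\le\#\{i:\sigma_i\le C\eta\}+2C^{-2}n(C\eta).
\]
Taking $C$ large, we get $\sigma_{K+m}\lesssim K/N$ at every scale $K$. By interlacing, the $K$-th singular value of $\widehat A:=J(X_0-z_N)$ is $\mathcal O(K/N)$. By the choice of $W$, this is the first bound in \eqref{eq:F3}.

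The case $K=K_0$ shows that $\|A^*A-\widehat A^*\widehat A\|\lesssim(k/N)^2$. Together with \eqref{eq:wstar} this gives $(A^*A+w_*)^{-1}=(\widehat A^*\widehat A+w_0)^{-1}+o(1)$ in norm. Write $\widehat A=(A_1,A_2)$, where $A_1$ consists of the first $m$ columns. By the Schur complement formula, the upper left $m\times m$ block of $(\widehat A^*\widehat A+w_0)^{-1}$ is
\[
w_0^{-1}\big(I+A_1^*(A_2A_2^*+w_0)^{-1}A_1\big)^{-1}.
\]
The block $A_1$ contains no diagonal entry of $X_0-z_N$. It therefore has i.i.d.\ centered entries, independent of $A_2$. By a second moment bound, interlacing and \eqref{eq:ll},
\[
A_1^*(A_2A_2^*+w_0)^{-1}A_1=\big\langle(A_2A_2^*+w_0)^{-1}\big\rangle I+\OP(N^{-1/2}t^{-2})=t^{-1}(I+\oP(1)).
\]
Since $w_0=t^2\theta(1+o(1))$, the block equals $(t\theta)^{-1}(I+\oP(1))$. Multiplying by $\tau k$ gives the claim about $\E P_{ii'}$.
\end{proof}

Now take $z=z_N$, and let $\Psi_0$ be an isometry onto $\ker Y$. The matrix $\cY_{>K_0}(\zeta)$ is a multiple of $Y(I-N^{-1/2}\zeta Y^+J_0)$. By Lemma~\ref{lem:smin}, with probability $1-o(1)$,
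\[
\Psi(\zeta):=(I-N^{-1/2}\zeta Y^+J_0)^{-1}\Psi_0
\]
is a frame at scale $K_0$, and $\|\Theta\|_R=\OP(R\Lambda N^{-1/2})$. Also $\|\Psi_1\|_2^2=\kappa$ and $\Psi_0\Psi_0^*=P$. Hence \eqref{eq:F1} and \eqref{eq:F2} at scale $K_0$ follow from Lemma~\ref{lem:const} and the concentration of the quantities \eqref{eq:conc}.

At any scale $K$, the kernel of $\cY_{>K}(0)$ is contained in $\ker Y$. So any frame at that scale satisfies $\|T_{\le K}\Psi_0\|_2^2\le\Tr T_{\le K}PT_{\le K}^*$. The expectation of the right-hand side is at most $t^{-1}K\|\E P\|\lesssim\delta^2K$. This proves the second bound in \eqref{eq:F3} at all scales.

\subsection{From one scale to the next}\label{sec:step}
Let $\Psi$ be a frame at scale $K>L$ that satisfies \eqref{eq:F1}--\eqref{eq:F3}, and put $K':=K/M$. In this subsection $\cG,D,T$ denote the rows $K'+1,\dots,K$ of these matrices. In particular, $\cG$ is independent of $\Psi,D,T$. The new constraints on the kernel are given by the $(K-K')\times(K+m)$ matrix
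\[
(\cG+D-\zeta T)\Psi(\zeta)=F+Z(\zeta),\qquad F:=(\cG+D)\Psi_0,\qquad Z(\zeta):=(\cG+D)\Theta(\zeta)-\zeta T\Psi(\zeta).
\]
Because $\Psi_0^*\Theta=0$, the matrices $\cG\Psi_0$ and $\cG\Theta$ are conditionally independent. All the estimates below are obtained from conditional moment bounds and Markov's inequality.

\emph{The kernel at $\zeta=0$.} The matrix $\cG\Psi_0$ is standard Gaussian, so $\|(\cG\Psi_0)^+\|=\OP(M/\sqrt K)$ by \eqref{eq:wishart}. By \eqref{eq:F3} and \eqref{eq:param}, $\|D\|=\OP(\delta\sqrt K)$. Hence the singular values of $F$ equal those of $\cG\Psi_0$ up to factors $1+\OP(\delta M)$, uniformly. It follows that
\begin{equation}\label{eq:Fplus}
\|F^+\|=\OP(M/\sqrt K),\qquad\|F^+\|_2^2=M(1+\oP(1)).
\end{equation}
Let $Q$ be an isometry onto $\ker\cG\Psi_0$. Its range is a uniformly distributed subspace of dimension $K'+m$. We have $\|F^+FQ\|=\|F^+D\Psi_0Q\|=\OP(\delta M)$. Projecting $Q$ onto $\ker F$ and orthonormalizing, we obtain an isometry $\Phi_0$ onto $\ker F$ with
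\begin{equation}\label{eq:PhiQ}
\|\Phi_0-Q\|=\OP(\delta M)=\oP(M^{-1/2}).
\end{equation}

\emph{The new frame.} Applying \eqref{eq:chevet} to each Taylor coefficient gives $\|\cG\Theta\|_R=\OP(\sqrt K\alpha_K)$. By \eqref{eq:param},
\begin{equation}\label{eq:DT}
\|D\Theta\|_R=\OP(\delta\sqrt K\alpha_K),\qquad\|\zeta T\Psi\|_R=\OP(Rt^{-1/2})=\OP(\sqrt K\alpha_K/M).
\end{equation}
So $\|F^+Z\|_R=\OP(M\alpha_K)=\oP(1)$. With probability $1-o(1)$ we may therefore define
\[
\Phi(\zeta):=(I+F^+Z(\zeta))^{-1}\Phi_0,\qquad\Psi':=\Psi\Phi .
\]
Since $F+Z=F(I+F^+Z)$, the columns of $\Phi(\zeta)$ are a basis of $\ker(F+Z(\zeta))$. Since $\Phi_0^*F^+=0$, we have $\Phi_0^*\Phi=I$. Thus $\Psi'$ is a frame at scale $K'$.

\emph{The norm of $\Theta'$.} The bound on $\|F^+Z\|_R$ loses a factor $M$, while $\alpha_{K'}=\sqrt M\alpha_K$. We recover the difference because $\Phi_0$ has only $K'+m$ columns. Conditionally on $F$, the bounds \eqref{eq:chevet} and \eqref{eq:Fplus} give, for $j\ge1$,
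\[
\E\|F^+\cG\Psi_j\Phi_0\|\lesssim\big(\|F^+\|\sqrt{K'}+\|F^+\|_2\big)\|\Psi_j\|=\OP(\sqrt M)\,\|\Psi_j\| .
\]
Hence $\|F^+\cG\Theta\Phi_0\|_R=\OP(\sqrt M\alpha_K)$. By \eqref{eq:DT}, the other terms of $F^+Z\Phi_0$ are $\OP(\alpha_K)$. The terms of order two and higher in the Neumann series for $\Phi$ are $\OP(M^2\alpha_K^2)=\oP(\alpha_K)$. Therefore
\begin{equation}\label{eq:PhiR}
\|\Phi-\Phi_0\|_R=\OP(\sqrt M\alpha_K).
\end{equation}
Since $\Theta'=\Theta\Phi+\Psi_0(\Phi-\Phi_0)$, we get $\|\Theta'\|_R=\OP(\alpha_{K'})$.

\emph{The first conservation law.} Differentiating at $\zeta=0$ gives
\[
\Psi_1'=\Psi_1\Phi_0-\Psi_0F^+\cG\Psi_1\Phi_0-\Psi_0F^+(D\Psi_1-T\Psi_0)\Phi_0 .
\]
By \eqref{eq:haar}, \eqref{eq:PhiQ} and \eqref{eq:F1}, we have $\|\Psi_1\Phi_0\|_2^2=M^{-1}(1+\oP(1))$. In particular the first term is negligible. By \eqref{eq:F3} and \eqref{eq:Fplus}, the third term has Hilbert--Schmidt norm $\OP(\delta M)=\oP(1)$. Conditionally on $F$, the squared Hilbert--Schmidt norm of the second term has mean
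\[
\|F^+\|_2^2\,\|\Psi_1\Phi_0\|_2^2=1+\oP(1),
\]
and its variance is at most $\|F^+\|^2\|F^+\|_2^2\|\Psi_1\Phi_0\|_2^4=\OP(1/K')$. Thus $\|\Psi_1'\|_2^2=1+\oP(1)$, and \eqref{eq:F1} holds at scale $K'$.

\emph{The second conservation law.} By \eqref{eq:PhiQ} and \eqref{eq:PhiR}, $\|\Phi-Q\|_R=\oP(M^{-1/2})$. It follows that $\|\bm e_i\Psi'-\bm e_i\Psi Q\|_R=\oP(\sqrt{K'/N})$. The first identity in \eqref{eq:haar}, applied to each Taylor coefficient, gives $\|\bm e_i\Psi Q\|_R=\OP(\sqrt{K'/N})$. The second identity and polarization give
\[
(\Psi_0QQ^*\Psi_0^*)_{ii'}=M^{-1}(\Psi_0\Psi_0^*)_{ii'}+\oP(K'/N).
\]
This proves \eqref{eq:F2} at scale $K'$.

The number of scales is bounded, so Proposition~\ref{prop:frame} follows by induction.\qed

\section{The pair correlation: Proof of Theorem~\ref{theo:pair}}

We compute the covariance exactly for the spherical chain and then let $L\to\infty$. Let $s_\mu$ be the Schur polynomial of a partition $\mu$. Let $(a|b)$ be the hook whose first row has length $a+1$ and whose first column has length $b+1$.

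\begin{lemma}\label{lem:hook}
Let $G_1,G'$ be independent $L\times L$ standard Gaussian matrices. Let $\mathsf r=\mathrm{diag}(r_1,\dots,r_L)$ with $|r_i|\le1$, and put $G_2:=\mathsf rG_1+(I-\mathsf r\mathsf r^*)^{1/2}G'$. Then
\[
\Cov\big(\log|\det G_1|^2,\log|\det G_2|^2\big)=\sum_{a=0}^\infty\sum_{b=0}^{L-1}\frac1{(a+b+1)^2}\,\frac{s_{(a|b)}(|r_1|^2,\dots,|r_L|^2)}{s_{(a|b)}(1,\dots,1)} .
\]
\end{lemma}

\begin{proof}
For a standard Gaussian $G$, the eigenvalues $y_1,\dots,y_L$ of $GG^*$ have density proportional to $\prod_{i<j}(y_i-y_j)^2\prod_i\ee^{-y_i}$. Let $\ell_n$ be the Laguerre polynomials, which are orthonormal for $\ee^{-y}\dif y$. The functions
\[
\mathcal L_\mu(G):=\frac{\det[\ell_{\mu_i+L-i}(y_j)]}{\det[\ell_{L-i}(y_j)]},
\]
indexed by partitions with at most $L$ parts, form an orthonormal basis of the square integrable bi-unitarily invariant functions of $G$. Each is a polynomial in the entries of $G$ and their conjugates, with top degree part $c_\mu s_\mu(GG^*)$ for some $c_\mu\neq0$. It is orthogonal to the invariant polynomials of lower degree. By averaging over the unitary groups, it is then orthogonal to all polynomials of lower degree. So $\mathcal L_\mu$ is the Wick product $c_\mu\,{:}s_\mu(GG^*){:}$, and Mehler's formula \cite[Chapter~4]{Jan} gives
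\[
\E[\mathcal L_\mu(G_2)\,|\,G_1]=c_\mu\,{:}s_\mu(\mathsf rG_1G_1^*\mathsf r^*){:}\,.
\]
We multiply by $\mathcal L_{\mu'}(G_1)$ and take the expectation. In doing so we may replace $G_1$ by $UG_1$ and average over the Haar measure. By Schur orthogonality, $\int s_\mu(S_1US_2U^*)\,\dif U=s_\mu(S_1)s_\mu(S_2)/s_\mu(I)$. Therefore
\[
\E\,\mathcal L_{\mu'}(G_1)\mathcal L_\mu(G_2)=\delta_{\mu\mu'}\,s_\mu(\mathsf r^*\mathsf r)/s_\mu(I).
\]

It remains to expand $\log|\det G|^2=\sum_i\log y_i$ in this basis. By Andr\'eief's identity, the coefficient of $\mathcal L_\mu$, for $\mu\ne\emptyset$, vanishes unless $\{\mu_i+L-i\}$ is obtained from $\{0,\dots,L-1\}$ by replacing a single index $p$ with some $q\ge L$. This means that $\mu=(a|b)$, $p=L-1-b$ and $q=L+a$. In that case the coefficient is $\pm\int\ell_p\ell_q\log y\,\ee^{-y}\dif y$. The equation $(y\ee^{-y}\ell_n')'=-n\ee^{-y}\ell_n$ and the identity $\ell_q'=-\sum_{n<q}\ell_n$ give
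\[
(q-p)\int_0^\infty\ell_p\ell_q\log y\,\ee^{-y}\dif y=\int_0^\infty(\ell_p\ell_q'-\ell_q\ell_p')\,\ee^{-y}\dif y=-1 .
\]
Since $q-p=a+b+1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:pair}]
We have $\xi^L_j(g)=\frac1{4\pi}\int\Delta g(\omega)\log|\det(A_j+L^{-1/2}\omega B_j)|^2\,\dif^2\omega$. After normalization, the matrices \eqref{eq:chain} at $(0,\zeta)$ and $(j,\omega)$ are a pair as in Lemma~\ref{lem:hook}. Here $|r_i|^2=\rho^2x$ for $i\le j$ and $|r_i|^2=x$ for $i>j$, where
\[
x=x(\zeta,\omega):=1-\frac{|\zeta-\omega|^2/L}{(1+|\zeta|^2/L)(1+|\omega|^2/L)} .
\]
Writing $k:=a+b+1$, we obtain
\begin{equation}\label{eq:covL}
\Cov\big(\xi_0^L(f),\xi_j^L(g)\big)=\frac1{16\pi^2}\sum_{a=0}^\infty\sum_{b=0}^{L-1}\frac{w_{a,b}\,I_k}{k^2},\qquad I_k:=\iint\Delta f(\zeta)\Delta g(\omega)\,x^k\,\dif^2\zeta\,\dif^2\omega .
\end{equation}
The weight $w_{a,b}\in[0,1]$ is $s_{(a|b)}$ evaluated at $j$ arguments $\rho^2$ and $L-j$ arguments $1$, divided by $s_{(a|b)}(1,\dots,1)$.

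Suppose that $a/L\to\alpha>0$ and $b/L\to\beta\in(0,1)$. Take a uniformly random semistandard tableau of shape $(a|b)$ with entries in $[L]$. Then $w_{a,b}=\E\rho^{2n}$, where $n$ is the number of entries larger than $L-j$. There are $\binom{L-c+a}a\binom{L-c}b$ tableaux with corner entry $c$. The ratio of these numbers for $c+1$ and $c$ is at most $L/(L+a)$, so the corner entry is tight. Given $c$, the rest of the first row is a uniform multiset of size $a$ in $\{c,\dots,L\}$. The rest of the first column is an independent uniform subset of size $b$ of $\{c+1,\dots,L\}$. The multiplicities of the last $j$ letters thus become independent. They are geometric with mean $\alpha$ in the row, and Bernoulli with mean $\beta$ in the column. Hence
\[
w_{a,b}\to\Big(\frac{1-\theta\beta}{1+\theta\alpha}\Big)^j,\qquad x^k\to\ee^{-s|\zeta-\omega|^2},\qquad s=\alpha+\beta .
\]

On the supports of $f$ and $g$ we have $|x^k-1|\lesssim k/L$ and $x^k\le\ee^{-k|\zeta-\omega|^2/(2L)}$ for large $L$. Since $\int\Delta f=0$, this gives $|I_k|\lesssim\min\{k/L,L/k\}$. So \eqref{eq:covL} is a Riemann sum in $(\alpha,\beta)\in(0,\infty)\times(0,1)$, dominated by the integrable function $C\min\{s^{-1},s^{-3}\}$. Its limit is
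\[
\frac1{16\pi^2}\int_0^1\!\dif\beta\int_0^\infty\frac{\dif\alpha}{s^2}\Big(\frac{1-\theta\beta}{1+\theta\alpha}\Big)^j\iint\Delta f(\zeta)\Delta g(\omega)\,\ee^{-s|\zeta-\omega|^2}\dif^2\zeta\,\dif^2\omega .
\]
With $y=|\zeta-\omega|^2$ we have $\Delta_\zeta\Delta_\omega\ee^{-sy}=16s^2(2-4sy+s^2y^2)\ee^{-sy}$. We integrate by parts and exchange the order of integration. This is allowed for $j\ge1$, because $s^{-1}(1+\theta\alpha)^{-1}$ is integrable. By \eqref{eq:Cj2} we obtain the claimed formula.

Finally, the spherical ensemble is determinantal with a Hermitian kernel \cite{Kri}, and in our scaling its intensity is at most $1/\pi$. So $\xi_0^L(f)$ and $\xi^L_j(g)$ have bounded moments of all orders. By Theorem~\ref{theo:limit}, the left-hand side of \eqref{eq:covL} converges to $\Cov(\xi_0(f),\xi_j(g))$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:gft}}\label{sec:gft}

It is enough to compare the joint laws of finitely many variables $\Xi^N_j(f)$ and $\widehat\Xi^N_j(f)$ with real $f\in C_c^\infty(\C)$. Let $Y$ be one of the corresponding minors. Up to a factor $1+\mathcal O(1/N)$, it satisfies Assumption~\ref{ass}. Put $\nu:=\eps^2/10$ and
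\[
\mathcal S_\eta:=\frac1{4\pi}\int\Delta f(\zeta)\log\det\big(|Y-z_\zeta|^2+\eta^2\big)\,\dif^2\zeta .
\]
By Girko's formula, $\mathcal S_0$ is the linear statistic of $Y$. From now on $\eta:=N^{-1-\nu}$.

\emph{Regularization.} We claim that $\mathcal S_\eta-\mathcal S_0=\oP(1)$ under Assumption~\ref{ass}. Let $\sigma_i$ be the singular values of $Y-z_\zeta$. The difference of the two logarithms is
\[
\mathfrak d(\zeta):=\sum_i\log(1+\eta^2/\sigma_i^2)\ge0 .
\]
By \eqref{eq:ll}, $\sum_i(1+N^2\sigma_i^2)^{-1}\prec1$. Hence $\mathfrak d(\zeta)\prec N^{-\nu}$ on the event $\sigma_1\ge N^{-1-\nu/2}$, and $\mathfrak d(\zeta)\prec1$ on the event $\sigma_1\ge N^{-C_0}$. By \eqref{eq:lsv}, these two events fail with probability $\mathcal O(N^{-\nu/2})$ and $\mathcal O(N^{-10})$, respectively. On the event $\|Y\|\le4$, writing $\det(Y-z_\zeta)$ as a product over eigenvalues shows that $\|\mathfrak d\|_{L^2(\operatorname{supp}f)}\lesssim N^2$. By Fubini's theorem and the Cauchy--Schwarz inequality,
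\[
\E\Big[\mathbf 1_{\|Y\|\le4}\int|\Delta f|\,\mathfrak d\Big]\lesssim N^{-\nu/4}.
\]
This proves the claim.

\emph{Comparison.} Let $F$ be a smooth function, with bounded derivatives, of the finitely many variables $\mathcal S_\eta$. We regard it as a function of the $\mathcal O(N^2)$ independent entries of $X$ and $\widehat X$. For $s\in[0,1]$, give each rescaled entry the law of $\widetilde\chi$ with probability $s$ and the law of $\chi$ otherwise. This mixture satisfies Assumption~\ref{ass}. The derivative of $\E F$ in $s$ is a sum over the entries. Each term is the change in $\E F$ when that single entry is switched from $N^{-1/2}\chi$ to $N^{-1/2}\widetilde\chi$.

Fix one entry $x$. By \eqref{eq:entry} and a resolvent expansion, the following holds with very high probability with respect to the other entries. For all $|x|\le N^{-1/2+\nu}$ and all $\zeta$ in the supports of the test functions, every entry of the resolvents $G^{z_\zeta}(\ii\eta)$ is at most $N^{2\nu}$ in absolute value. A derivative of order $p\ge1$ of $\log\det(|Y-z_\zeta|^2+\eta^2)$ in $(x,\overline x)$ is a sum of products of $p$ such entries. So the derivatives of $F$ of order $p\le5$ are $\mathcal O(N^{2p\nu})$. Outside this event, or for larger $|x|$, they are bounded by a fixed power of $N$, and the contribution of these cases is negligible.

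We expand $F$ around $x=0$ to fourth order and use the moment matching stated after \eqref{eq:chit}. This gives
\[
\Big|\frac{\dif}{\dif s}\E F\Big|\lesssim N^2\big(tN^{-2}N^{8\nu}+N^{-5/2}N^{10\nu}\big)=N^{-2\nu}+N^{-1/2+10\nu}.
\]
The right-hand side tends to zero, which proves the lemma.\qed

\end{document}
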